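\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{const}[thm]{Construction}
\newtheorem*{rem}{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\ct}{\mathrm{ct}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\STop}{STop}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Conf}{Conf}
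\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator*{\colim}{colim}

\title[Automorphisms of $p$-complete $E_n$-operads]{Homotopy Automorphisms of the $p$-completion of $E_n$-operads as a Localization of Homeomorphism Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the space of homotopy automorphisms of the $p$-completed operad of little $n$-discs, for every prime $p$ and every $n\geq 6$. Its group of components is $\ZZ_p^\times$. Its identity component is the $p$-completion of the $B\ZZ/p$-nullification of the group of orientation preserving homeomorphisms of $\RR^n$. We prove that the same localization describes the limit of the embedding calculus tower of a diffeomorphism group in degrees at least three. As an application, we show that no connected cover of the diffeomorphism group of the $n$-disc is an infinite loop space.
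\end{abstract}

\maketitle

\section*{Introduction}

For $n\geq 3$, the operad of little $n$-discs $E_n$ is assembled from its rationalization $E_n^{\QQ}$ and its completions $\hat E_n$ at the primes $p$. The study of its homotopy automorphisms divides accordingly. The rational half of the problem is solved. Building on \cite{FTW}, Fresse and Willwacher \cite{FW} obtained an equivalence of simplicial monoids
\[
\Aut^h(E_n^{\QQ})\sim\QQ^\times\ltimes Z_\bullet(\mathsf{GC}_n^2),\qquad n\geq 2,
\]
where $\mathsf{GC}_n^2$ is Kontsevich's graph complex. On the $p$-adic side, Horel \cite{Horel} identified the automorphisms of $\hat E_2$ with the pro-$p$ Grothendieck--Teichm\"uller group, and Boavida de Brito and Horel \cite{BH} made this group act on every $\hat E_n$. We know of no description of $\Aut^h(\hat E_n)$ for $n\geq 3$ in the literature.

The natural candidate is geometric. The group $\Top(n)$ of homeomorphisms of $\RR^n$ acts on $E_n$ up to coherent homotopy. Dwyer and Hess asked whether $\Top(n)\to\Aut^h(E_n)$ is an equivalence, and Krannich and Kupers \cite{KK} proved that it is not, for any $n\geq 3$. The goal of this paper is to show that the candidate becomes correct after one standard localization.

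We fix a prime $p$. A space $X$ is \emph{null} if the map $X\to\Map(B\ZZ/p,X)$ is an equivalence. The Sullivan conjecture, proved by Miller \cite{Miller}, asserts that finite dimensional complexes are null. We say that $X$ is \emph{local} if it is null and local with respect to mod $p$ homology, and we write $L_p$ for the localization onto local spaces. This functor preserves finite products, and hence groups. For a connected $H$-space, $L_pX$ is the $p$-completion of the $B\ZZ/p$-nullification of $X$, which is the functor studied by Neisendorfer \cite{Neisendorfer}. Let $\STop(n)$ be the identity component of $\Top(n)$. Our main statement reads as follows.

\begin{thm}\label{thm:main}
Let $n\geq 6$. The action of $\STop(n)$ on $\hat E_n$ identifies $L_p\STop(n)$ with the identity component of $\Aut^h(\hat E_n)$, and the degree in arity two identifies the group of components with $\ZZ_p^\times$. We thus have a fiber sequence of groups
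\[
L_p\STop(n)\longrightarrow\Aut^h(\hat E_n)\longrightarrow\ZZ_p^\times .
\]
\end{thm}

So the $p$-adic counterpart of the graph complex is the homeomorphism group itself, forced to satisfy the Sullivan conjecture. The theorem has consequences for classical groups.

\begin{cor}\label{cor:applications}
Let $n\geq 6$.
\begin{enumerate}
\item Every homotopy action of $\STop(n)$ on the $p$-completion of a simply connected finite complex extends uniquely to the identity component of $\Aut^h(\hat E_n)$.
\item The space $\Top(n)$ is not null.
\item No connected cover of $\Diff_\partial(D^n)$ is an infinite loop space.
\end{enumerate}
\end{cor}

Embedding calculus does not converge for diffeomorphism groups \cite{KK}. The same localization tells us what its limit $T_\infty$ is.

\begin{thm}\label{thm:manifolds}
Let $M$ be a compact connected smooth manifold of dimension at least $8$, which is closed or spin. Let $Y$ and $T$ be the universal covers of the identity components of $\Diff_\partial(M)$ and $T_\infty\Emb_\partial(M,M)$. Then $\hat T$ is local, and $L_pY\to\hat T$ is an isomorphism on $\pi_i$ for all $i\geq 3$.
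\end{thm}

The proof of Theorem \ref{thm:main} has two parts of unequal length. The short part combines three known results: Miller's theorem, McGibbon's theorem that $L_p$ kills simply connected infinite loop spaces \cite{McGibbon}, and the theorem of Krannich and Kupers that $\Omega^{n+1}(\Aut^h(E_n)/\Top(n))$ is an infinite loop space for $n\geq 6$. This argument does not control the degrees $\leq 2$, because $L_p$ kills neither circles nor discrete groups. The long part supplies these degrees, in the following form.

\begin{thm}\label{thm:low}
For $n\geq 4$, the action on $\hat E_n(2)\sim\hat S^{n-1}$ induces isomorphisms $\pi_0\Aut^h(\hat E_n)\simeq\ZZ_p^\times$ and $\pi_i\Aut^h(\hat E_n)\simeq\pi_i^s\otimes\ZZ_p$ for $1\leq i\leq n-3$.
\end{thm}

The arity filtration does not give this result, since the connectivity of its layers tends to $-\infty$. We regroup these layers by orthogonal calculus, so that the $g$-th layer plays the role of the graphs with $g$ loops. This layer is the value at a point of a functor on open subsets $M\subset\RR^d$, which is built from spaces of maps from graphs of rank $g$ to $M$. For connected $M$ the functor is constant in low degrees. It also satisfies an induction theorem, in the sense of Dress, for coverings of a torus of dimension $g+1$. No nonzero constant functor does so, and the low degrees must vanish.

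We rely on the comparison between topological embeddings and operad maps of Boavida de Brito and Weiss \cite{BW,BWtorus}, who also identified $\colim_m\Map(E_m,E_{m+c})$ with $G/G(c)$ for $c\geq 3$. The use of bounded geometry in orthogonal calculus goes back to Weiss and Williams \cite{WW} (see \cite{ME} for embeddings). Our description of derivatives by graphs adapts ideas of Arone \cite{Arone}. We leave the cases $n=3,4,5$ of Theorem \ref{thm:main} open, and we do not claim that its fiber sequence splits.

After fixing conventions, we prove two lemmas on polynomial functors in Section \ref{sec:poly}. We present $\Aut^h(\hat E_n)$ as the limit of a tower in Section \ref{sec:tower}, and we filter the derivatives of embedding spaces by graphs in Section \ref{sec:bounded}. The induction argument and the proof of Theorem \ref{thm:low} occupy Section \ref{sec:induction}. Section \ref{sec:local} contains the proofs of the other statements and can be read directly after this introduction.

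\setcounter{section}{-1}
\section{Notation and conventions}

All limits, colimits, fibers and mapping spaces are derived. Homology and cochains have coefficients in $\FF_p$. We write $\hat X$ for the $p$-completion of $X$, $X\langle k\rangle$ for its $k$-connected cover, and $\Sp$ for the sphere spectrum. A \emph{finite extension} of given spectra is a spectrum with a finite filtration whose quotients are among them.

The letters $U,V,W$ denote finite dimensional inner product spaces. We write $V+W$ for the direct sum, $gV$ for $V\otimes\RR^g$, $S(V)$ for the unit sphere and $S^V$ for the one-point compactification. The little discs operad $E_V$ has $E_V(0)=*$, and we complete it arity-wise. We have $\Map(\hat E_V,\hat E_V)\sim\Map(E_V,\hat E_V)$. The homology operad is generated in arity two, so an endomorphism of $\hat E_V$ is invertible exactly when its degree on $\hat E_V(2)$ is a unit.

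For a tower of spectra $X_\bullet=(X_w)$ we set $H^*_\ct(X_\bullet)=\colim_wH^*(X_w)$. The tower is \emph{uniformly bounded} if there is $c$ with $H_i(X_w)=0$ for all $i<c$ and all $w$. If a compact Lie group acts on a uniformly bounded tower with $H^i_\ct=0$ for $i<b$, then the tower of homotopy orbits has the same two properties, by the orbit spectral sequence.

We use orthogonal calculus \cite{Weiss} for functors with values in pointed spaces or spectra. We write $T_gF$ for the polynomial approximations and $\Theta_gF$, $g\geq1$, for the derivatives. The fiber $D_gF(V)$ of $T_gF(V)\to T_{g-1}F(V)$ is $(S^{gV}\wedge\Theta_gF)_{hO(g)}$, or its infinite loop space. A superscript indicates the variable. We use the following facts.
\begin{itemize}
\item The functor $T_gF$ depends only on the values of $F$ on spaces of large dimension. A map which is $((g+1)\dim V-c)$-connected for all large $V$ induces an equivalence on $T_g$.
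\item The operations $T_g$ and $\Theta_g$ preserve finite limits and filtered colimits, and they commute in different variables. On spectrum-valued functors they preserve all colimits. We have $\Theta_g\Omega^\infty F=\Theta_gF$. The operation $T_g$ commutes with shifts $F\mapsto F(V+-)$, and a shift smashes $\Theta_gF$ with $S^{gV}$.
\item The unstable derivatives satisfy $F^{(0)}=F$ and fit in fiber sequences $F^{(m+1)}(V)\to F^{(m)}(V)\to\Omega^mF^{(m)}(V+\RR)$. For the homogeneous functor of degree $g$ with derivative $\Theta$, the $m$-th one is $(S^{gV}\wedge\Theta)_{hO(g-m)}$ if $m\leq g$, and it is zero if $m>g$.
\end{itemize}
The derivatives $\partial_m$ of the identity functor in Goodwillie's calculus \cite{Goodwillie} are wedges of spheres $S^{1-m}$.

\section{Two lemmas on polynomial functors}\label{sec:poly}

We say that a functor $F(U,W)$ \emph{has restrictions} if there is a map $F(U+U',W)\to F(U,W+U')$, natural in $U,U',W$, which is the identity for $U'=0$. The first lemma will spare us any analysis of stabilization maps.

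\begin{lemm}\label{lem:retract}
If $F$ has restrictions, then $T_w^WF$ and $\Theta_w^WF$ are polynomial of degree $\leq w$ in $U$. In particular $T_0^WF$ is constant in $U$.
\end{lemm}

\begin{proof}
Let $F_w=T_w^WF$. We have a map $F_w(U+U',W)\to F_w(U,W+U')$ whose target is polynomial of degree $\leq w$ in $U'$. It therefore factors through $T_w^{U'}$ of the source. At $U'=0$, this gives a natural retraction of $F_w\to T_w^UF_w$, and a retract of a polynomial functor is polynomial. The claim on $\Theta_w^WF=\Theta_w^WF_w$ follows because $\Theta_w^W$ commutes with $T_w^U$.
\end{proof}

The second lemma reads a derivative from a window of degrees.

\begin{lemm}\label{lem:window}
Let $F_\bullet$ be a tower of spectrum-valued polynomial functors of degree $\leq v$, such that $F_\bullet(U)$ is uniformly bounded for each $U$.
\begin{enumerate}
\item The towers $\Theta_gF_\bullet$ are uniformly bounded. If the values of $F_w$ are bounded below and of finite type, then so are its derivatives.
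\item If $H_\ct^{g\dim U+j}(F_\bullet(U))=0$ for $i-g^2\leq j\leq i$ and all large $U$, then $H^i_\ct(\Theta_gF_\bullet)=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
The spectrum $F^{(g)}(U)$ is a finite extension of spectra $\Sigma^{-a}F(U+\RR^b)$ with $0\leq b\leq g$ and $0\leq a\leq gb$. This applies to $\Theta_vF_w=F_w^{(v)}(0)$. Since $T_{v-1}F_w$ is the cofiber of $D_vF_w\to F_w$, we get (1) by descending induction on the degree.

The spectrum $F_w^{(g)}(U)$ is also a finite extension of $(S^{g'U}\wedge\Theta_{g'}F_w)_{hO(g'-g)}$, for $g\leq g'\leq v$. By (1), we have $H^i(\Theta_gF_w)=H^{i+g\dim U}(F_w^{(g)}(U))$ for $U$ large, independently of $w$. The term $\Sigma^{-a}F_w(U+\RR^b)$ contributes to this group through the cohomology of $F_w(U+\RR^b)$ in degree $g\dim(U+\RR^b)+i-(gb-a)$. As $0\leq gb-a\leq g^2$, this proves (2).
\end{proof}

\section{The tower associated to topological Stiefel manifolds}\label{sec:tower}

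In this section, we write the endomorphisms of $\hat E_V$ as a limit of polynomial functors of $V$, and we compute the constant term of these functors.

\subsection{The tower}
Let $\cX(V,W)$ be the space of locally flat topological embeddings $V\to V+W$ which fix the origin. We identify it with the equivalent space of germs at the origin. It is a functor of $V$ by products with the identity, and of $W$ by inclusion. Restriction of embeddings shows that it has restrictions. By \cite[Theorem 1.1]{BWtorus} and \cite{BW}, there is an equivalence, natural in $W$,
\[
\cX(V,W)\sim\Map(E_V,E_{V+W})\qquad\text{for }\dim W\geq 3,\ \dim(V+W)\geq 5 .
\]

\begin{prop}\label{prop:limit}
For $\dim V\geq 3$, we have $\Map(E_V,\hat E_V)\sim\lim_w(T_w^W\hat\cX)(V,0)$.
\end{prop}

\begin{proof}
Let $\Map_{\leq k}$ be the mapping space of operads truncated in arity $k$. By \cite{GoeW}, $\Map_{\leq k}(E_V,O)$ is built from the spaces $O(j)$, $j\leq k$, by finite limits, and $\Map(E_V,E_{V+W})\to\Map_{\leq k}(E_V,E_{V+W})$ is $k(\dim W-2)$-connected. For large $W$, all the spaces involved are simply connected and of finite type, so completion commutes with these limits. Hence $T_w^W\hat\cX$ agrees with $T_w^W\Map_{\leq k}(E_V,\hat E_{V+W})$ for $k>w$. After exchanging the limits over $w$ and $k$, it remains to see that the tower of $W\mapsto\hat E_{V+W}(j)$ converges at $W=0$.

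The configuration space $E_{V+W}(j)$ is an iterated fibration with fibers $S^W\wedge Y$, where $Y$ is a wedge of spheres $S(V)$. The tower of such a fiber is the Goodwillie tower of the identity. At $W=0$ it converges with increasing connectivity, because $Y$ is simply connected. The claim follows by induction on $j$.
\end{proof}

An element of $\cX(V,W)$ is in particular a map $f\colon V\to V+W$ with $f^{-1}(0)=\{0\}$. The space of such maps is equivalent to $\Map(S(V),S(V+W))$, and its colimit over $V$ is $\Omega^\infty S^W$, pointed by the inclusion $S^0\to S^W$. We get a natural map $\delta\colon\cX(V,W)\to\Omega^\infty S^W$, whose target is constant in $V$ and polynomial of degree $1$ in $W$. For $w\geq1$, we set
\[
F_w(V)=\mathrm{fib}\bigl((T_w^W\hat\cX)(V,0)\to\Omega^\infty\hat\Sp\bigr),
\]
the fiber over $1$. By Lemma \ref{lem:retract}, $F_w$ is polynomial of degree $\leq w$. By Proposition \ref{prop:limit}, $\lim_wF_w(\RR^n)$ is the fiber of the map of groups
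\begin{equation}\label{eq:degree}
\Aut^h(\hat E_n)\to GL_1(\hat\Sp)
\end{equation}
given by the stable action on $\hat E_n(2)$.

\subsection{The constant term}

\begin{prop}\label{prop:constant}
The space $\lim_wT_0F_w$ is contractible.
\end{prop}

\begin{proof}
The local complement of an embedding $V\to V+W$ is a space $Y\sim S(W)$, and it comes with an equivalence $S(V)*Y\sim S(V+W)$. For $\dim W\geq 3$, this construction gives an equivalence from $\colim_V\cX(V,W)$ to the space $G/G(W)$ of pairs formed by a space $Y\sim S(W)$ and an equivalence $\Sigma^\infty\Sigma Y\sim S^W$ (see \cite[p.~147]{Lashof}). Enlarging $W$ corresponds to taking joins with spheres, and $\delta$ corresponds to the composite $S^0\to\Sigma^\infty\Sigma Y\sim S^W$. The fiber of $\delta$ is thus the space $\cB_1(W)$ of pairs $(Y,\phi)$, where $\phi\colon\Sigma^\infty_+S(W)\to\Sigma^\infty_+Y$ is an equivalence over $\Sp$. We have $T_0F_w=(T_w\hat\cB_1)(0)$.

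Let $P_k$ be the Goodwillie approximations of the identity functor on unpointed spaces (see \cite{Goodwillie} and \cite[\S6.1.2]{Lurie}). The space $P_1Y$ is the fiber of $\Omega^\infty\Sigma^\infty_+Y\to\Omega^\infty\Sp$ over $1$, so $\phi$ is a map $S(W)\to P_1Y$. For $k\geq 2$, the functor $P_k$ is the fiber of a map $P_{k-1}\to R_k$, where
\[
R_kY=\Omega^\infty\bigl(\Sigma\partial_k\wedge(\tilde\Sigma^\infty Y)^{\wedge k}\bigr)_{h\Sigma_k},\qquad\tilde\Sigma^\infty Y=\mathrm{fib}(\Sigma^\infty_+Y\to\Sp).
\]
Every functor $P$ which preserves the point has an assembly map $P(Y)*A\to P(Y*A)$, natural in $P$. Hence the spaces $\cB_k(W)$ of pairs $(Y,\phi)$ with a lift of $\phi$ to $P_kY$ form a functor of $W$. Since $\phi$ identifies $R_kY$ with $R_kS(W)$, we have natural fiber sequences
\[
\cB_k(W)\to\cB_{k-1}(W)\to\cG_k(W)=\Map(S(W),R_kS(W)).
\]

Let $Z_k(W)=(\Sigma^{1-k}\partial_k\wedge S^{kW})_{h\Sigma_k}$. The cofiber sequence $S(W)_+\to S^0\to S^W$ shows that $\cG_k$ is the infinite loop space of the cofiber of $\Sigma^{-W}Z_k(W)\to Z_k(W)$. These two functors are homogeneous of degrees $k-1$ and $k$. So $\cG_k$ is polynomial of degree $\leq k$, and $\cG_k(0)=*$. The same holds after completion. It follows that $(T_w\hat\cB_w)(0)\sim(T_w\hat\cB_1)(0)$.

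The space of pairs $(Y,\phi)$ with a lift of $\phi$ to $Y$ itself is contractible for $\dim W\geq3$, and it maps to $\cB_k(W)$ by a $k(\dim W-2)$-connected map. Thus $T_w\hat\cB_{w+1}\sim*$. The transition map $T_0F_{w+1}\to T_0F_w$ factors through $(T_w\hat\cB_{w+1})(0)$, so it is null.
\end{proof}

\section{Bounded embeddings and the graph filtration}\label{sec:bounded}

We now relate the derivatives of $\cX$ to spaces of smooth embeddings, where we can vary the source. We fix a space $V$ of dimension $d$. A \emph{region} is the interior $M$ of a compact smooth submanifold of codimension zero in $V$. We write $Z=V\setminus M$ and
\[
N(W)=(V\times W)\setminus(Z\times 0)\sim M*S(W).
\]

\subsection{Spaces of bounded embeddings}

\begin{const}
Let $\cE_V(U,W)$ be the space of smooth embeddings $V\times U\to V\times U\times W$ at bounded distance from the inclusion, together with a path of linear injections from their derivative to that of the inclusion. We require these data to be standard outside the product of a compact set with $U$. Families are continuous for the weak topology, with uniform bounds and supports over compact parameter spaces.

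We define $\cE_Z(U,W)$ in the same way, with the source $Z\times U$. We let $\cE_M(U,W)\subset\cE_V(U,W)$ consist of the elements which are standard near $Z\times U$. Finally, we let
\[
\cE_M(U,W_1,W_2)\subset\cE_M(U,W_1+W_2)
\]
consist of the elements which send $M\times U$ into $N(W_1)\times U\times W_2$. Note that $\cE_M(U,W_1,0)=\cE_M(U,W_1)$.

These spaces are functors of $U$ by products, and of $W,W_1,W_2$ by inclusion. They are covariant in $M$. They have restrictions with respect to $U$ and the last variable.
\end{const}

For each of these spaces $\cE$, let $\cE^c$ be the subspace of elements which have compact support in the direction of $U$ as well. Conjugation by the translations of $U$ gives a natural map $\cE^c\to\Omega^U\cE$, which is an equivalence.

This is the usual delooping of bounded topology (compare \cite[\S1]{WW}), and we recall the argument. It suffices to treat one line of $U$ at a time, with coordinate $u$. The subspaces $\cE_\pm$ of elements which are standard for $\pm u\gg0$ are contracted by translation. By isotopy extension, the passage to germs at $u=+\infty$ is a fibration on $\cE$ and on $\cE_-$, with fibers $\cE_+$ and $\cE_+\cap\cE_-$. So $\cE_+\cap\cE_-$ is the homotopy pullback $\cE_+\times_{\cE}\cE_-\sim\Omega\cE$. The argument applies equally to locally flat embeddings.

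\begin{prop}\label{prop:compare}
Let $g\geq 1$. We have a cofiber sequence, natural in $M$, and an equivalence:
\begin{gather*}
\Theta_g^UT_w^W\cE_M\to\Theta_g^UT_w^W\cE_V\to\Theta_g^UT_w^W\cE_Z,\\
\Theta_g^UT_w^W\cE_V\sim\Theta_g^UT_w^W\,\Omega^{d+1}\cX(V+U,W).
\end{gather*}
They are $O(g)$-equivariant and compatible with the towers in $w$.
\end{prop}

\begin{proof}
Consider a map of functors with restrictions which is an equivalence after $\Omega^U$, for each $U$ and large $W$. It induces an equivalence on $\Theta_v^W$ for $v\geq1$. As $T_0^W$ is constant in $U$, it induces an equivalence on $\Theta_g^UT_w^W$. So we only need natural maps, and we may test them on the compactly supported versions.

The map from $\cE_M$ to the fiber of $\cE_V\to\cE_Z$ passes this test by isotopy extension. For the second claim, let $\cE^t$ be the space of bounded locally flat embeddings with the same support condition as $\cE_V$, but with no path of derivatives. Taking germs maps $\cE^t$ to the space $\mathcal S\sim\Omega^d\cX(V+U,W)$ of maps $V\times U\to\cX(V+U,W)$ with compact support in the direction of $V$. Rescaling joins a smooth germ to its derivative, so we get natural maps
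\[
\cE_V\to\mathrm{fib}(\cE^t\to\mathcal S)\leftarrow\Omega\mathcal S .
\]
With compact supports, the first map is an equivalence by smoothing theory and immersion theory, and the second by the Alexander trick (see \cite[Theorem A]{Lashof} and \cite{ST}).
\end{proof}

\subsection{The graph filtration}
By a \emph{graph}, we mean a finite connected graph with black and white vertices, in which each edge joins a black vertex to a white one. Suppose that $\Gamma$ has $h$ black vertices. For $x\in N^h$, we write $\Map_x(\Gamma,N)$ for the space of maps which send these vertices to $x$. For $M\subset N$, we write $\Map(\Gamma;M,N)$ for the space of maps which send them into $M$. We denote compactly supported sections by $\Sec_c$.

\begin{prop}\label{prop:graphs}
Let $(A,N,\cE)$ be either $(M,N(W_1),\cE_M(U,W_1,-))$, or $(Z,V,\cE_Z(U,-))$ with $W_1=0$. We allow $Z=V$. For $v\geq 1$ and each $U$, the spectrum $\Theta_v\cE$ is a finite extension of spectra
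\[
\Sigma^{a+b\dim U}\Sec_c\bigl(A^h;\,S^{v(V+W_1)}\wedge\Map_x(\Gamma,N)_+\bigr).
\]
Here $\Gamma$ is a graph with $h\geq1$ black vertices and first Betti number $b=v-h+1$, and $1-2v-b\leq a\leq v^2$. The filtration is natural in $M$ and $W_1$.
\end{prop}

\begin{proof}
We have $\Theta_v\cE=\Sigma^U\Theta_v\cE^c$. We write $A'=A\times U$ and $N'=N\times U$, and we denote the last variable by $W$.

\emph{Step 1: embedding calculus.} By \cite{GK,GW}, the map from $\cE^c$ to the $(v+1)$-st stage of its embedding calculus tower is $((v+1)\dim W-c)$-connected. The first stage is a space of maps $A'\to N'\times W$, which is constant in $W$. By \cite{WeissEmb}, the $r$-th layer, $r\geq2$, is the space of compactly supported $\Sigma_r$-equivariant sections over $\Conf_r(A')$ of a bundle. Its fiber $\Phi(x)$ is the total fiber at $x$ of the cube $R\mapsto\Conf_R(N'\times W)$, $R\subset\{1,\dots,r\}$.

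In the first case, this is the tower of the presheaf on all of $V\times U$ formed by the embeddings which are standard near $Z\times U$ and send the other points into $N'\times W$. It is therefore natural in $M$, and the maps on layers are extension by zero.

The action of $\Sigma_r$ on $\Conf_r(A')$ is free. So $\Theta_v\cE^c$ is a finite extension of the spectra $\Sec_c(\Conf_r(A');\Theta_v\Phi(x))_{h\Sigma_r}$.

\emph{Step 2: partitions.} For a partition $\pi$ of $\{1,\dots,r\}$, let $F_\pi$ be the space of $r$-tuples of paths in $N'\times W$, starting at $x$, whose endpoints are distinct within each block of $\pi$. Let $\pi_R$ be the partition into $R$ and singletons, and let $\hat1$ be the partition with one block. Then $\Phi(x)$ is the fiber of $F_{\hat 1}\to\lim_RF_{\pi_R}$, where $R$ runs over the proper subsets.

The space $F_\pi$ is the product of the $F_{\pi_R}$ over the blocks $R$ of $\pi$, and $F_{\pi_R}$ is contractible for $|R|\leq1$. So the diagram $(F_\pi)_{\pi\neq\hat1}$ is right Kan extended from $(F_{\pi_R})_R$. Hence $\Phi(x)$ is also the fiber of $F_{\hat1}\to\lim_{\pi\neq\hat1}F_\pi$.

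\emph{Step 3: linearization.} The space $F_\pi$ is $(\dim W-2)$-connected. To compute $\Theta_v$, we may replace it by its Goodwillie layers $(\partial_m\wedge(\Sigma^\infty F_\pi)^{\wedge m})_{h\Sigma_m}$, $m\leq v$.

For a partition $\lambda$, let $e(\lambda)$ be $r$ minus its number of blocks. Let $\Delta_\lambda(x)$ be the space of tuples of paths whose endpoints agree within each block of $\lambda$. The space $F_\pi$ is the complement of a union of such subspaces in a contractible space. Inclusion--exclusion filters $\Sigma^\infty F_\pi$, with one quotient for each nondiscrete $\lambda$ which refines $\pi$. By the Thom collapse and the homology of the partition lattice, this quotient is a wedge of copies of
\[
\Sigma^{-e(\lambda)}S^{e(\lambda)(V+W_1+U+W)}\wedge\Delta_\lambda(x)_+ .
\]

The $m$-th smash power thus has quotients indexed by tuples $(\lambda_1,\dots,\lambda_m)$. Such a quotient is homogeneous of degree $\sum e(\lambda_i)$ in $W$, so we keep those for which this sum is $v$. It occurs exactly for the $\pi$ which are refined by the join $\bigvee\lambda_i$. The fiber of Step 2 therefore retains exactly the tuples with $\bigvee\lambda_i=\hat1$. For these tuples, we have $v\geq r-1$.

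\emph{Step 4: sections.} The spaces $\Delta_\lambda(x)$ are defined for all $x\in(A')^r$. Inclusion--exclusion filters the sections over $\Conf_r(A')$, with one quotient for each partition $\mu$. It is a wedge of copies of $\Sigma^{-e(\mu)}\Sec_c((A')^h;-)$, where $h$ is the number of blocks of $\mu$.

On this diagonal, we have $\prod_i\Delta_{\lambda_i}(x)\sim\Map_x(\Gamma,N)$ for the following graph $\Gamma$. Its black vertices are the blocks of $\mu$. Its white vertices are the blocks of size $\geq2$ of the $\lambda_i$, and each element of such a block gives an edge. This graph is connected, and its first Betti number is $b=v-h+1\geq e(\mu)$.

The desuspensions met so far add up to $(m-1)+v+e(\mu)\leq 2v-1+b$. The factors which involve $U$ contribute $(1+v-h)\dim U=b\dim U$ suspensions.

\emph{Step 5: symmetries.} Let $G\subset\Sigma_r\times\Sigma_m$ be the stabilizer of $(\lambda_1,\dots,\lambda_m,\mu)$. It acts on $\RR^v=\bigoplus_i\RR^{e(\lambda_i)}$, where the $i$-th summand is spanned by the differences of basis vectors of $\RR^r$ within the blocks of $\lambda_i$. The summands are nonzero, and together they span the reduced permutation representation of $\Sigma_r$. So this action is faithful.

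The contribution to $\Theta_v$ is obtained by applying $O(v)_+\wedge_G-$. We filter it by the cells of the compact manifold $O(v)/G$, whose dimension is at most $v^2$.
\end{proof}

For $Z=V$, this shows that the $W$-derivatives of $\cX$ are finite spectra. We also get the following estimate.

\begin{cor}\label{cor:connected}
If $M$ is connected and nonempty, then $H_i(\Theta_g^UT_w^W\cE_Z)=0$ at $W=0$, for all $i<g(d-3)-d+3$ and all $w$.
\end{cor}

\begin{proof}
The spectrum in question is a finite extension of $(\Theta_g^U\Theta_v^W\cE_Z)_{hO(v)}$, $v\leq w$. The spaces $\Map_x(\Gamma,V)$ are contractible. By Alexander duality, $H^*_c(Z)$ lies in degrees $\leq d-2$. A quotient of Proposition \ref{prop:graphs} has therefore its homology at bounded distance from $b\dim U$. For $b=g$, this homology lies in degrees at least
\[
g\dim U+(1-2v-g)+vd-(v-g+1)(d-2)=g\dim U+g(d-3)-d+3 .
\]
We conclude by Lemmas \ref{lem:retract} and \ref{lem:window}, applied to a constant tower.
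\end{proof}

\section{Induction over coverings of tori and proof of Theorem \ref{thm:low}}\label{sec:induction}

We now bound the layers of the functors $F_w$ from below, in the limit over $w$. We first compute the effect of the variable $W_1$ on the spaces $\Map(\Gamma;M,N(W_1))$. We then construct a diagram of tori whose colimit these spaces preserve.

\subsection{Completed spaces of graphs}
We regard a graph $\Gamma$ as a simplicial set. For a space $Y$ of finite type, let $\cC(\Gamma,Y)$ be the realization of the simplicial cochain complex $[s]\mapsto C^*(Y^{\Gamma_s})$.

\begin{lemm}\label{lem:completion}
Let $M$ be a nonempty connected region, and let $\Psi(W)=S^{vW}\wedge\Map(\Gamma;M,N(W))_+$. The spectra $(T_w\Psi)(0)$ have no homology in negative degrees, and $\colim_wC^*((T_w\Psi)(0))\sim\cC(\Gamma,M)$, naturally in $M$.
\end{lemm}

\begin{proof}
The space $\Map(\Gamma;M,N(W))$ is the totalization of the cosimplicial space of maps $\Gamma_s\to N(W)$ which send the degeneracies of the black vertices into $M$. Let $\Psi_s(W)$ be the $s$-th partial totalization of its chains, smashed with $S^{vW}$.

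We have $\tilde C_*(N(W))\sim S^W\wedge\tilde C_*(M)$. So the fiber of $\Psi_s\to\Psi_{s-1}$ is a finite extension of the functors
\[
\Sigma^{-s}S^{(v+a)W}\wedge C_*(M)^{\otimes h}\otimes\tilde C_*(M)^{\otimes a},\qquad a\geq s .
\]
They are homogeneous, and their homology lies in degrees $\geq s\dim W$, because $M$ is connected. Hence $\Psi_s$ is polynomial, and $(T_w\Psi_s)(0)$ has no homology in negative degrees.

For $W\neq 0$, the space $N(W)$ is simply connected, so $C_*\Psi(W)=\lim_s\Psi_s(W)$ by the Eilenberg--Moore theorem. Thus $T_wC_*\Psi\sim T_w\Psi_s$ for $s\geq w$. We pass to cochains and to the colimit over both $w$ and $s$. The result is the colimit of the duals of the $\Psi_s(0)$, which is $\cC(\Gamma,M)$.
\end{proof}

\subsection{A diagram of tori}

\begin{lemm}\label{lem:orbit}
Let $K=(\ZZ/p)^r$, $r\geq1$, and let $B_K=\colim_{H\subsetneq K}B(K/H)$, where the colimit runs over the poset of proper subgroups. Then $H_r(B_K)\neq0$.
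\end{lemm}

\begin{proof}
Let $t_r$ be the cofiber of $C_*(B_K)\to\FF_p$. We prove that $H_{r+1}(t_r)\neq0$. This is clear for $r=1$.

For $r\geq2$, choose a line $L\subset K$, and remove from our poset the $p^{r-1}$ hyperplanes complementary to $L$. In the remaining poset, the subgroups containing $L$ are cofinal, by the adjunction $H\mapsto H+L$. Its colimit is therefore $B_{K/L}$. We put the hyperplanes $H_0$ back, and we use that $K/H=H_0/H\times L$ for $H\subset H_0$. This gives a cofiber sequence
\[
\bigoplus_{H_0}t_{r-1}\otimes C_*(BL)\to t_{r-1}\to t_r .
\]
The first term has a larger $H_r$ than the second, since $H_r(t_{r-1})\neq0$ and $p^{r-1}>1$. Hence $H_{r+1}(t_r)\neq0$.
\end{proof}

\begin{prop}\label{prop:tori}
Let $g\geq1$ and $\ell\geq g+3$. There is a finite poset $I$ and a diagram of spaces $\TT_\sigma\to\TT$, $\sigma\in I$, all equivalent to a torus of dimension $g+1$, with the following properties.
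\begin{enumerate}
\item The nerve $B$ of $I$ has $H^{g+1}(B)\neq0$.
\item For every graph $\Gamma$, the fiber of $\cC(\Gamma,\TT)\to\lim_{\sigma}\cC(\Gamma,\TT_\sigma)$ has its cohomology in a finite range of degrees. If $b_1(\Gamma)\leq g$, this cohomology vanishes in degrees $\leq\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Pi=\ZZ^{g+1}$ and $K=\Pi/p\Pi$. The simplicial $K$-set $\mathrm{hocolim}_{H\subsetneq K}E(K/H)$ has orbit space $B_K$. It has no fixed point, and the fixed set of each proper subgroup is contractible. Let $\mathsf E$ be its $\ell$-skeleton, subdivided so that $\mathsf E$ and $B=\mathsf E/K$ are simplicial complexes with a regular action.

Let $I$ be the poset of simplices of $B$, ordered by reverse inclusion, and let $O_\sigma$ be the $K$-orbit of simplices over $\sigma$. For $H\subset K$, we have $\colim_\sigma O_\sigma^H\sim\mathsf E^H$, and this space is $(\ell-1)$-connected if $H\neq K$. We take $\TT_\sigma=(O_\sigma)_{h\Pi}$ and $\TT=B\Pi$. Property (1) follows from Lemma \ref{lem:orbit}.

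Let $\Pi_j=\Pi/p^j\Pi$ for $j\geq1$, and let $\TT_\sigma^j=(O_\sigma)_{h\Pi_j}$. We have $C^*(\TT_\sigma)\sim\colim_jC^*(\TT^j_\sigma)$. Each $\TT^j_\sigma$ is the classifying space of a finite $p$-group, so the Eilenberg--Moore theorem applies to it \cite{Dwyer}. We obtain
\[
\cC(\Gamma,\TT_\sigma)\sim\colim_jC^*\Map(\Gamma,\TT_\sigma^j),
\]
and similarly for $\TT$. The cohomology of this complex is the tensor product of $H^*(\TT_\sigma)$ with a space of locally constant functions, placed in degree zero. This proves the first part of (2).

We also have
\[
\colim_\sigma\Map(\Gamma,\TT^j_\sigma)\sim\Bigl(\coprod_\rho\mathsf E^{\,\mathrm{im}\,\rho}\Bigr)_{h\Pi_j},\qquad\Map(\Gamma,B\Pi_j)\sim\Bigl(\coprod_\rho*\Bigr)_{h\Pi_j},
\]
where $\rho$ runs over $\Hom(\pi_1\Gamma,\Pi_j)$. If $b_1(\Gamma)\leq g$, then no $\rho$ surjects onto $K$. The map between these two spaces is then $\ell$-connected, for every $j$.
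\end{proof}

\subsection{The connectivity of the layers}
For $g\geq1$, we consider the tower of spectra
\[
\Lambda_w=\bigl(S^{g\RR^n}\wedge\Theta_g^V(T_w^W\cX)(-,0)\bigr)_{hO(g)} .
\]

\begin{prop}\label{prop:layers}
We have $H^i_\ct(\Lambda_\bullet)=0$ for $i<g(n-4)+2$.
\end{prop}

\begin{proof}
Let $x\in H^i(\Lambda_v)$ with $i<g(n-4)+2$. We show that $x$ dies in the tower. Choose $\ell\geq g+3$ such that
\[
i+g+2<gn+2-3v+\ell,
\]
and take the diagram of Proposition \ref{prop:tori}. We replace its maps by inclusions of finite complexes, using mapping cylinders. We then embed the largest complex in a space $V$ of large dimension $d$ and take nested regular neighborhoods. This gives an equivalent diagram of connected regions $M_\sigma\subset M_\top$. For a functor $\Phi$ from regions to spectra, we set
\[
\Err\Phi=\mathrm{cofib}\bigl(\colim_\sigma\Phi(M_\sigma)\to\Phi(M_\top)\bigr).
\]
For a constant functor, we have $\Err\Phi=\Phi\wedge\Sigma B$.

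For a functor $F$ of $U$, let
\[
\cD F=\Sigma^{d+1}\bigl(S^{g\RR^n}\wedge S^{-gV}\wedge\Theta_g^UF\bigr)_{hO(g)} .
\]
All other variables are evaluated at $0$ in what follows. By Proposition \ref{prop:compare}, we have $\cD T_w^W\cE_V\sim\Lambda_w$, and a cofiber sequence
\[
\Lambda'_w(M)\to\Lambda_w\to\Lambda''_w(M),\qquad\Lambda'_w(M)=\cD T_w^W\cE_M,\quad\Lambda''_w(M)=\cD T_w^W\cE_Z .
\]

\emph{Step 1: the map to the constant functor.} The operation $\cD$ shifts the connectivity of $\Theta_g^UF$ by $d+1+g(n-d)$. By Corollary \ref{cor:connected}, $\Lambda''_w(M)$ has no homology below degree $g(n-3)+4$ when $M$ is connected. The same then holds for $\Err\Lambda''_w$. As $i+g+2<g(n-3)+4$, the map
\begin{equation}\label{eq:injective}
H^{i+g+2}_\ct(\Lambda_\bullet\wedge\Sigma B)\to H^{i+g+2}_\ct(\Err\Lambda'_\bullet)
\end{equation}
is injective.

\emph{Step 2: a factorization.} Let $Q_w(M)=\cD T_w^{W_1}T_v^{W_2}\cE_M$. The identity $\cE_M(U,W_1)=\cE_M(U,W_1,0)$ gives a map $\Lambda'_w(M)\to Q_w(M)$. We also have a map
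\[
\cE_M(U,W_1,W_2)\to(T_v^W\cE_V)(U,W_1+W_2),
\]
whose target is polynomial of degree $\leq v$ in each of $W_1$ and $W_2$. For $w\geq v$, it induces a map $Q_w(M)\to\Lambda_v$. The composite of our two maps is $\Lambda'_w(M)\to\Lambda_w\to\Lambda_v$. All of this is natural in $M$ and $w$.

\emph{Step 3: induction.} We claim that $H^{i+g+2}_\ct(\Err Q_\bullet)=0$. The spectrum $\Err Q_w$ is a finite extension of the spectra $(\cD\Xi_w)_{hO(u)}$, $1\leq u\leq v$, where
\[
\Xi_w(U)=\Err\bigl(T_w^{W_1}\Theta_u^{W_2}\cE_M\bigr).
\]
These functors are polynomial of degree $\leq u$ in $U$, by Lemma \ref{lem:retract}.

Atiyah duality on $M^h$ identifies the quotients of Proposition \ref{prop:graphs} with
\[
\Sigma^{a+b\dim U+(b-1)d}\,S^{uW_1}\wedge\Map(\Gamma;M,N(W_1))_+,\qquad a\geq1-3v .
\]
By Lemma \ref{lem:completion}, the tower $\Xi_\bullet(U)$ is uniformly bounded. By the same lemma and Proposition \ref{prop:tori}, such a quotient contributes to $H^*_\ct(\Xi_\bullet(U))$ only at bounded distance from the degree $b\dim U$. For $b=g$, it contributes only above the degree $g\dim U+(g-1)d+1-3v+\ell$.

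Lemma \ref{lem:window} now shows that $\Theta_g\Xi_\bullet$ is uniformly bounded, with $H^j_\ct=0$ for $j<(g-1)d+1-3v+\ell$. We may therefore pass to the orbits of $O(g)\times O(u)$. After the shift by $d+1+g(n-d)$, the vanishing holds for $j<gn+2-3v+\ell$. This covers $j=i+g+2$, by our choice of $\ell$.

\emph{Step 4: conclusion.} Let $c\in\tilde H^{g+2}(\Sigma B)$ be nonzero. By Steps 2 and 3, the class $x\otimes c$ lies in the kernel of \eqref{eq:injective}. By Step 1, it vanishes in $H^*_\ct(\Lambda_\bullet)\otimes\tilde H^*(\Sigma B)$. Hence $x$ vanishes in $H^i_\ct(\Lambda_\bullet)$.
\end{proof}

\begin{rem}
The rational analogue of this proposition is false: the one-loop graphs of $\mathsf{GC}^2_n$ occur in arbitrarily low homotopical degrees. The prime enters through Proposition \ref{prop:tori}, because the $p$-completion of a torus retains its coverings of $p$-power degree.
\end{rem}

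\begin{proof}[Proof of Theorem \ref{thm:low}]
The $W$-derivatives of $\cX$ are finite. So each $\Lambda_w$ is bounded below and of finite type, by Lemma \ref{lem:window}. Completion tensors the homotopy groups of $\cX$ and of its $W$-derivatives with $\ZZ_p$. Hence $D_gF_w(\RR^n)\sim\Omega^\infty\hat\Lambda_w$ for $g\geq1$.

Let $b=g(n-4)+2$. The truncation $\tau_{<b}(\hat\Lambda_w/p^k)$ has finitely many nonzero homotopy groups, which are finite $p$-groups. By Proposition \ref{prop:layers} and induction on its Postnikov tower, the map from $\hat\Lambda_{w'}$ to this truncation is null for $w'$ large. So $\pi_i\hat\Lambda_{w'}\to\pi_i\hat\Lambda_w/p^k$ is zero for $i<b$. These groups are compact, so there is no $\lim^1$ term, and $\lim_w\hat\Lambda_w$ has no homotopy below degree $b$. Note that $b\geq n-2$.

Since $F_w$ is polynomial, we have $\lim_wF_w(\RR^n)=\lim_gY_g$, where $Y_g=\lim_wT_gF_w(\RR^n)$. The space $Y_0$ is contractible by Proposition \ref{prop:constant}, and the fiber of $Y_g\to Y_{g-1}$ is $(n-3)$-connected. So each $Y_g$ is $(n-3)$-connected, and the transition maps are surjective on $\pi_{n-2}$. The fiber of \eqref{eq:degree} is therefore $(n-3)$-connected.

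It remains to see that \eqref{eq:degree} is surjective on $\pi_0$. The Grothendieck--Teichm\"uller group acts on $\hat E_n$, and the degree of this action is the cyclotomic character \cite{BH}, which maps onto $\ZZ_p^\times$.
\end{proof}

\section{The localization of homeomorphism groups and proof of Theorem \ref{thm:main}}\label{sec:local}

We use two theorems of Miller \cite[Theorems A and 1.5]{Miller}: a finite dimensional complex is null, and the $p$-completion of a nilpotent null space is null. Null spaces and local spaces are closed under limits and under passage to a union of components. Null spaces are also closed under extensions and coverings.

We say that $X$ is \emph{acyclic} if $L_pX\sim*$. A map with acyclic fibers is an $L_p$-equivalence, since it is the colimit of the maps from its fibers to a point. Thus acyclic spaces are closed under extensions, and a connected space is acyclic as soon as its loop space is. The following spaces are acyclic.
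\begin{itemize}
\item Simply connected spaces with uniquely $p$-divisible homotopy groups, since they have the mod $p$ homology of a point.
\item The spaces $K(A,1)$ for $A$ a torsion abelian group, by extensions and filtered colimits.
\item The spaces $K(A,m)$ for $m\geq2$. For torsion-free $A$, use the fiber sequence $K(A\otimes\QQ/A,1)\to K(A,2)\to K(A\otimes\QQ,2)$.
\item Simply connected infinite loop spaces, by McGibbon's theorem \cite{McGibbon}.
\end{itemize}

\begin{lemm}\label{lem:acyclic}
Let $F$ be a connected space whose fundamental group is torsion and abelian. Let $F'\to F$ be a map whose fiber has uniquely $p$-divisible homotopy groups in all large degrees. If some connected cover of some iterated loop space of $F'$ is an infinite loop space, then $F$ is acyclic.
\end{lemm}

\begin{proof}
For large $k$, there is $j$ such that $\Omega^j(F'\langle k\rangle)$ is a simply connected infinite loop space. Delooping $j$ times, we see that $F'\langle k\rangle$ is acyclic. The fiber of $F'\langle k\rangle\to F\langle k\rangle$ is $(k-1)$-connected, and its homotopy groups are uniquely $p$-divisible above degree $k$. It is acyclic, and hence so is $F\langle k\rangle$. Finally, the Postnikov stage $\tau_{\leq k}F$ is an extension of acyclic Eilenberg--MacLane spaces.
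\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The claim on components is part of Theorem \ref{thm:low}. Let $A$ be the identity component of $\Aut^h(\hat E_n)$. The space $\Map(E_n,\hat E_n)$ is a limit of the spaces $\hat E_n(k)$, which are completions of simply connected finite complexes. Hence $A$ is local. It suffices to prove that the fiber $F$ of $\STop(n)\to A$ is acyclic.

The composite of $SO(n)\to A$ with \eqref{eq:degree} is the $J$-homomorphism. By Theorem \ref{thm:low}, it follows that $\pi_1\STop(n)\to\pi_1A$ is surjective, and that $\pi_2A$ is finite. The space $\Top(n)/O(n)$ is $2$-connected \cite{KS}, so $\pi_1\STop(n)=\ZZ/2$. Thus $F$ is a connected group with finite $\pi_1$.

Let $F'$ be the base component of the fiber of $\Top(n)\to\Aut^h(E_n)$. By \cite[Corollary E]{KK}, $\Omega^nF'$ is an infinite loop space for $n\geq6$. In positive degrees, the fiber of $F'\to F$ is the loop space of the fiber of $\Map(E_n,E_n)\to\Map(E_n,\hat E_n)$.

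The maps $E_n(k)\to\hat E_n(k)$ have fibers with uniquely $p$-divisible homotopy groups. They are therefore right orthogonal to the map from the mod $p$ Moore space $S^2\cup_pe^3$ to a point. This property passes to limits. So the fiber of $F'\to F$ has uniquely $p$-divisible homotopy groups in large degrees, and Lemma \ref{lem:acyclic} applies.

We obtain $L_p\STop(n)\sim A$. This is an equivalence of groups, since $L_p$ preserves finite products.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:applications}]
We keep the notation $A$. If $X$ is local, then so is its group of homotopy automorphisms. As $L_p$ preserves finite products, maps of groups from $\STop(n)$ and from $A$ to this group form equivalent spaces. This proves (1).

The group $\pi_3A$ is finite by Theorem \ref{thm:low}, whereas $\pi_3\Top(n)$ has rank one \cite{KS}. If $\Top(n)$ were null, then $A$ would be the $p$-completion of $\STop(n)$. This contradiction proves (2).

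By Morlet's theorem, $\Diff_\partial(D^n)\sim\Omega^{n+1}(\Top(n)/O(n))$ (see \cite{KS}). If a connected cover of this space were an infinite loop space, then the fiber of $SO(n)\to\STop(n)$ would be acyclic, by Lemma \ref{lem:acyclic}. Then $A$ would be the $p$-completion of $SO(n)$, whose $\pi_3$ is $\ZZ_p$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifolds}]
The space $T_\infty\Emb_\partial(M,M)$ is a limit of spaces equivalent to finite dimensional manifolds of framed configurations. So $T$ is null and $\hat T$ is local. The fiber of $\Diff_\partial(M)\to T_\infty\Emb_\partial(M,M)$ is an infinite loop space, by \cite[Theorem B and Corollary D]{KK}.

Let $F$ be the fiber of $Y\to\hat T$. It is connected and $\pi_1F$ is abelian. Let $C$ be the quotient of $\pi_1F$ by its torsion subgroup. We factor our map as $Y\to Y'\to\hat T$, where the second map has fiber $K(C,1)$. The fiber of the first map satisfies the assumptions of Lemma \ref{lem:acyclic}, so $L_pY\sim L_pY'$.

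The space $Y'$ is simply connected, and it is null because $K(C,1)$ and $\hat T$ are. Hence $L_pY'$ is the $p$-completion of $Y'$. The fiber of $L_pY'\to\hat T$ is then the $p$-completion of $K(C,1)$, which is aspherical because $C$ is torsion-free. The conclusion follows.
\end{proof}

\end{document}
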